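\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}

\title{Large Genus Asymptotics for Spectral Gaps of Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the first nonzero eigenvalue $\lambda_1$ of the flat Laplacian on an area one translation surface of genus $g$, sampled from the Masur--Veech measure on an arbitrary stratum. We show that $\lambda_1 \ge c g (\log g)^{-3}$ with probability tending to one, uniformly in the stratum, so that $\lambda_1 = g^{1+o(1)}$. Some logarithmic correction is necessary, since $\lambda_1 \le C g/\log g$ with probability tending to one in the principal stratum. We also show that the expected diameter is at most $C g^{-1/2} (\log g)^2$ in every stratum, which answers a question of Masur--Rafi--Randecker. The lower bound on $\lambda_1$ and the diameter bound follow from an isoperimetric inequality, obtained by estimating a sum over separating degenerations through the large genus asymptotics of strata volumes.
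\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Spectral Gaps and Diameters}

Let $g > 1$ be an integer and let $\alpha = (m_1, m_2, \ldots, m_n)$ be a partition of $2g-2$. The \emph{stratum} $\cH(\alpha)$ parameterizes pairs $(X,\omega)$, where $X$ is a closed Riemann surface of genus $g$ and $\omega$ is a holomorphic one-form with labeled zeros of orders $m_1, m_2, \ldots, m_n$. The form $\omega$ equips $X$ with a flat metric having a cone point of angle $2\pi(m_i+1)$ at the $i$-th zero. We call the result a \emph{translation surface} and usually denote it by $X$. The locus $\cH_1(\alpha) \subset \cH(\alpha)$ of area one surfaces carries the Masur--Veech measure $\nu_1$, which is finite \cite{Mas,Vee}. We write $\PP_1$ for the associated probability measure and $\EE_1$ for its expectation. When a stratum is disconnected, we sample from all of it.

We will be interested in how well connected such a random surface is. One measure of this is its diameter $\diam(X)$. Another is its \emph{spectral gap}, the first nonzero eigenvalue of the Friedrichs extension of the flat Laplacian,
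\begin{equation}
\label{rayleigh}
\lambda_1(X) = \inf_f \frac{\int_X |\nabla f|^2}{\min_{b \in \mathbb{R}} \int_X (f-b)^2},
\end{equation}
where $f$ ranges over nonconstant Lipschitz functions on $X$. The inequality of Yang--Yau \cite{YY} shows that
\begin{equation}
\label{yangyau}
\lambda_1(X) \le 8\pi(g+1) \qquad \text{for every } X \in \cH_1(\alpha).
\end{equation}
On the other hand, every stratum contains area one surfaces with arbitrarily small spectral gap and arbitrarily large diameter.

\subsection{Large Genus Asymptotics}

For hyperbolic surfaces sampled from the Weil--Petersson measure, Mirzakhani \cite{Mir} showed that in large genus the spectral gap is typically bounded below and the diameter has order $\log g$. The gap is now known to be asymptotically optimal \cite{AM}. After rescaling to area one, these results correspond to a gap of order $g$ and a diameter of order $g^{-1/2} \log g$. Budzinski--Chapuy--Louf \cite{BCL} established an isoperimetric inequality and a logarithmic diameter for uniform triangulations of high genus.

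For translation surfaces, the large genus asymptotics of Masur--Veech volumes and of Siegel--Veech constants were determined by Aggarwal \cite{AggV,AggSV} and by Chen--M\"{o}ller--Sauvaget--Zagier \cite{CMSZ}; see also \cite{Ran}. They have since led to a detailed picture of the local geometry. Short saddle connections \cite{MRR2} and small clusters of zeros \cite{CM} obey Poisson statistics, and Bowen--Rafi--Vallejos \cite{BRV} identified the limiting surface seen from a random point. Local results of this kind do not exclude bottlenecks, and we know of no earlier lower bound on the typical size of \eqref{rayleigh}.

The closest global result is due to Masur--Rafi--Randecker \cite{MRR}. They bounded the expected \emph{covering radius}, which is the largest distance from a point to the set of zeros, by $20 (g^{-1} \log g)^{1/2}$ in every stratum. This controls the diameter in the minimal stratum $\cH_1(2g-2)$, where there is only one zero. In the introduction to \cite{MRR}, they leave open whether the expected diameter tends to zero in every stratum.

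\subsection{Results}

Our main result shows that, in every stratum, a random surface attains the universal bound \eqref{yangyau} up to a power of $\log g$.

\begin{thm}
\label{gaplower}
There exist constants $c, C > 0$ such that, for every integer $g > 1$ and every partition $\alpha$ of $2g-2$,
\[
\PP_1 \left[ \lambda_1(X) \ge \frac{c g}{(\log g)^3} \right] \ge 1 - \frac{C}{\log g}.
\]
\end{thm}

In contrast with the hyperbolic case, the logarithmic factor cannot be removed.

\begin{thm}
\label{gapupper}
There exists a constant $C > 0$ such that, for the principal stratum $\alpha = (1^{2g-2})$,
\[
\lim_{g \to \infty} \PP_1 \left[ \lambda_1(X) \le \frac{C g}{\log g} \right] = 1.
\]
\end{thm}

The next theorem answers the question of \cite{MRR}.

\begin{thm}
\label{diameter}
There exists a constant $C > 0$ such that, for every integer $g > 1$ and every partition $\alpha$ of $2g-2$,
\[
\EE_1 \big[ \diam(X) \big] \le \frac{C (\log g)^2}{\sqrt{g}}.
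\]
\end{thm}

\begin{rem}
The powers of $g$ in Theorems \ref{gaplower} and \ref{diameter} are optimal, by \eqref{yangyau} and by the lower bound on the covering radius in \cite[Proposition 3]{MRR}. We do not determine the optimal powers of $\log g$. In particular, a factor of $(\log g)^2$ separates Theorems \ref{gaplower} and \ref{gapupper}.
\end{rem}

Theorems \ref{gaplower} and \ref{diameter} are consequences of an isoperimetric inequality, Theorem \ref{isoperimetric} below. Its proof is based on the main idea of \cite{AggSV}. There, Siegel--Veech constants are written as sums over degenerations, using the formulas of Eskin--Masur--Zorich \cite{EMZ}. Each term involves a product of strata volumes and a ratio of factorials. Once the volumes are replaced by their asymptotics, the factorials outweigh the number of ways to distribute the zeros, and so the degenerations that disconnect the surface are negligible. Related cutting arguments appear in \cite{Mir,BCL}.

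The degenerations of \cite{EMZ} occur along homologous saddle connections, whereas we must cut along arbitrary polygonal curves, for which no exact formula is available. Our substitute is Proposition \ref{pieces}. It bounds the volume of a space of surfaces with $k$ prescribed boundary segments by a quantity of the same form as a stratum volume, with a loss of $g^{O(k)}$. This loss is independent of the size of the surface being cut off, and of how its zeros are clustered. The factorials therefore still dominate once that size exceeds a constant multiple of $k \log g$.

Section \ref{Preliminaries} collects the estimates that we use. We prove the isoperimetric inequality in Section \ref{Isoperimetry} and deduce Theorems \ref{gaplower} and \ref{diameter} in Section \ref{Gap}. Theorem \ref{gapupper} is established in Section \ref{Upper}.

\section{Miscellaneous Preliminaries}
\label{Preliminaries}

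\subsection{Notation}

Throughout, $c$ and $C$ denote positive constants that may change from line to line but do not depend on $g$ or $\alpha$. We may and will assume that $g$ is large. For a tuple $\beta = (b_1, \ldots, b_r)$ of nonnegative integers, set
\[
D(\beta) = \sum_{i=1}^r (b_i+1); \qquad \Pi(\beta) = \prod_{i=1}^r (b_i+1).
\]
A part equal to $0$ stands for a marked regular point. The stratum $\cH(\beta)$ has complex dimension $D(\beta)+1$, and a surface in it has $D(\beta)$ separatrices in each direction. We abbreviate
\[
D = D(\alpha) = 2g-2+n; \qquad L = \log D.
\]
Thus $g \le D \le 4g$ and $n \le D/2$. For $I \subseteq \{1, \ldots, n\}$, we write $\alpha_I = (m_i)_{i \in I}$.

If $\Sigma$ denotes the set of zeros and marked points of $X$, then $\cH(\beta)$ is locally modeled on $H^1(X,\Sigma;\CC)$ through period coordinates. Let $\nu$ be Lebesgue measure in these coordinates. Here and below, Lebesgue measures on cohomology groups and their rational subspaces are normalized so that classes with Gaussian integer periods form a lattice of covolume one. With the standard convention $\nu_1 (\cH_1(\beta)) = 2 (D(\beta)+1) \, \nu(\Area \le 1)$, homogeneity gives
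\begin{equation}
\label{zdef}
Z(\beta) := \int_{\cH(\beta)} e^{-\Area} \, d\nu = \frac{D(\beta)!}{2} \, \nu_1 \big( \cH_1(\beta) \big); \qquad \int_{\cH(\beta)} e^{-\theta \Area} \, d\nu = \theta^{-D(\beta)-1} Z(\beta).
\end{equation}

It is convenient not to fix the area, so we work with the probability measure
\[
\PP = Z(\alpha)^{-1} e^{-\Area} \, \nu
\]
on $\cH(\alpha)$, with expectation $\EE$. Under $\PP$, the area has the Gamma law with parameter $D+1$. It is independent of the area one rescaling $X_1$ of $X$, which has law $\PP_1$. In particular, $\Area(X) \in [D/2, 2D]$ outside an event of probability $2e^{-cD}$. Moreover,
\begin{equation}
\label{scaling}
\lambda_1(X_1) = \Area(X) \, \lambda_1(X); \qquad \diam(X) = \Area(X)^{1/2} \diam(X_1).
\end{equation}

\subsection{Large Genus Asymptotics for Volumes and Siegel--Veech Constants}

By \cite[Theorem 1.4]{AggV}, we have $\Pi(\alpha) \nu_1(\cH_1(\alpha)) = 4 + O(g^{-1})$ uniformly in $\alpha$. Adding a marked point multiplies $Z(\beta)$ by $D(\beta)+1$, and strata of tori have finite volume. Together with \eqref{zdef}, this gives the following.

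\begin{prop}[{\cite{AggV}}]
\label{volumes}
There exists a constant $R$ such that, for every nonempty stratum $\cH(\beta)$,
\[
R^{-1} \frac{D(\beta)!}{\Pi(\beta)} \le Z(\beta) \le R \, \frac{D(\beta)!}{\Pi(\beta)}.
\]
\end{prop}

We also need two Siegel--Veech estimates, which rest on \cite{AggV,AggSV,EMZ}. Theorems 4 and 5 of \cite{MRR} state that, for large $g$ and in any stratum, the expected number under $\PP_1$ of saddle connections of length at most $\ell$ is at most $Cg^2 \ell^2$. They also state that the expected number of maximal cylinders of circumference at most $\ell$ and area at least $a \in [0,1)$ is at most $C g \ell^2 (1-a)^{D-1}$. Integrating against the law of the area, we obtain the bounds $CD\ell^2$ and $C \ell^2 e^{-a}$ under $\PP$. We record them as follows.

\begin{prop}[{\cite{MRR}}]
\label{siegelveech}
For every $\ell > 0$, the probability under $\PP$ that $X$ has a saddle connection of length at most $\ell$ is at most $CD\ell^2$. Furthermore,
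\[
\EE \bigg[ \sum_{\mathcal{C}} \big( 1 + \Area(\mathcal{C}) \big) \bigg] \le C \ell^2,
\]
where $\mathcal{C}$ ranges over the maximal cylinders of circumference at most $\ell$.
\end{prop}

\subsection{Estimates}

The first lemma below plays the role of the factorial estimates in \cite[Section 2.3]{AggSV}. It uses the fact that each zero contributes at least $2$ to $D$.

\begin{lem}
\label{factorials}
For any integer $0 \le a \le D/2$, we have
\[
\frac{a! \, (D-a)!}{D!} \sum_{0 \le i \le a/2} \binom{n}{i} \le (D+1) \, 2^{-a}.
\]
\end{lem}

\begin{proof}
We may assume that $a > 0$. Set $\rho = a/D$ and $Q = \rho^a (1-\rho)^{D-a}$. The largest of the $D+1$ terms in the binomial expansion of $(\rho + (1-\rho))^D$ is $\binom{D}{a} Q$, so $\binom{D}{a}^{-1} \le (D+1) Q$. Since $\rho \le 1/2$ and $n \le D/2$, we have $\rho^i (1-\rho)^{n-i} \ge Q^{1/2}$ for $i \le a/2$. The sum in the lemma is therefore at most $Q^{-1/2}$. Finally, $-D^{-1} \log Q$ is a concave function of $\rho$ that equals $0$ at $\rho = 0$ and $\log 2$ at $\rho = 1/2$. Hence $Q^{1/2} \le 2^{-a}$.
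\end{proof}

\begin{lem}[Steinitz lemma, {\cite{GS}}]
\label{steinitz}
Any finite family of vectors in $\CC$ with sum zero and lengths at most $B$ can be ordered so that all partial sums have length at most $2B$.
\end{lem}

\section{An Isoperimetric Inequality}
\label{Isoperimetry}

In this section we show that a random translation surface has no short polygonal cut with a large region on both sides. In Section \ref{Cuts} we reduce this to a volume estimate for surfaces with boundary, which we prove in Section \ref{Pieces}.

\begin{definition}
Let $B \ge 1$. A triangulation of a translation surface by Euclidean triangles is \emph{$B$-regular} if every zero is a vertex, every edge has length at most $B$, and every triangle has area at least $D^{-B}$. Other vertices are permitted, and the vertices of a triangle need not be distinct.

For a set $A$ of triangles, let $\partial A$ be the set of edges between $A$ and its complement. Let $2\pi \kappa(A)$ be the sum of those angles of triangles in $A$ that are located at zeros, and put
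\[
\mu(A) = \Area(A) + \kappa(A).
\]
\end{definition}

Both $\kappa$ and $\mu$ are additive, and $\kappa(X) = D$. All edges and altitudes in a $B$-regular triangulation have length at least $2B^{-1} D^{-B}$.

\begin{thm}
\label{isoperimetric}
For every $B \ge 1$ there exists a constant $C > 0$ such that the following holds with $\PP$-probability at least $1 - CD^{-B}$. For every $B$-regular triangulation of $X$ and every set $A$ of its triangles with $\mu(A) \le \mu(X)/2$, we have
\[
\mu(A) \le C L \, |\partial A|.
\]
\end{thm}

For the rest of this section, constants may depend on $B$.

\subsection{A Sum Over Separating Cuts}
\label{Cuts}

A \emph{$k$-piece} is a compact connected translation surface $A$ whose boundary consists of $k$ numbered straight segments, called its \emph{sides}. Let $\Sigma_A$ consist of the endpoints of the sides and the interior zeros, and let $2\pi \Theta(A)$ be the total angle of $A$ at the points of $\Sigma_A$. We say that $A$ has \emph{type} $I \subseteq \{1, \ldots, n\}$ if its interior zeros are labeled by $I$ and have orders $\alpha_I$. We say that $A$ is \emph{$B$-regular} if it has a $B$-regular triangulation in which each side is an edge.

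Spaces of $k$-pieces have period coordinates in $H^1(A,\Sigma_A;\CC)$. The holonomies of the sides, oriented as the boundary of $A$, form the \emph{boundary vector}
\[
z \in V_k = \{ z \in \CC^k : z_1 + \cdots + z_k = 0 \}.
\]
Since $A$ is connected, the linear map $H^1(A,\Sigma_A;\CC) \to V_k$ is surjective, and it is also surjective on integer lattices. Let $\sigma_z$ denote Lebesgue measure on the space of pieces with boundary vector $z$.

The following estimate holds for \emph{every} $z$. This is needed because the two sides of a cut share their boundary vector, up to sign.

\begin{prop}
\label{pieces}
Fix integers $2 \le k \le D$ and $0 \le a \le D$, a subset $I \subseteq \{1, \ldots, n\}$, a vector $z \in V_k$, and $\theta \in \{ 1/2, 1 \}$. Let $\mathcal{P}$ be the set of $B$-regular $k$-pieces $A$ of type $I$ with boundary vector $z$, such that $\Area(A) \le 2D$ and $\Theta(A) \le a+k+1$. Then
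\[
\int_{\mathcal{P}} e^{-\theta \Area} \, d\sigma_z \le D^{Ck} \, \theta^{-a} \, \frac{a!}{\Pi(\alpha_I)}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{isoperimetric} Assuming Proposition \ref{pieces}]
Let $\Lambda$ be a large constant multiple of $L$, to be chosen below. Call $X$ \emph{bad} if $\Area(X) \le 2D$ and some $B$-regular triangulation of $X$ has a set $A$ of triangles with $\Lambda |\partial A| < \mu(A) \le \mu(X)/2$. It suffices to show that $X$ is bad with probability at most $D^{-B}$.

\emph{Step 1: Reduction to connected sides.} Here connectedness refers to the dual graph of the triangulation. Suppose that $X$ is bad. After replacing $A$ by one of its components, we may assume that $A$ is connected. Let $A_1, \ldots, A_r$ be the components of its complement. Each $A_i$ has connected complement, and $\sum_i |\partial A_i| = |\partial A|$.

If some $A_i$ satisfies $\mu(A_i) \ge \mu(X)/2$, then $A_i$ and its complement both have measure at least $\mu(A) > \Lambda |\partial A_i|$. Otherwise, since $\sum_i \mu(A_i) \ge \mu(A)$, some $A_i$ satisfies $\Lambda |\partial A_i| < \mu(A_i) < \mu(X)/2$. In either case we find a partition of the triangles into two connected sets, separated by $k$ edges, both of measure greater than $\Lambda k$. We have $k \ge 2$ because the boundary vector sums to zero, and $k \le D$ because $\mu(X) \le 3D$.

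\emph{Step 2: Marking the vertices of the cut.} The $k$ separating edges have at most $k$ distinct endpoints. Suppose that $q$ of these are not zeros. If we move each of these $q$ vertices by at most $D^{-B-2}$, then the triangulation remains $(B+1)$-regular, and the measures of the two sides change by less than $2$.

Define a \emph{$k$-cut} of a surface in $\cH(\alpha, 0^q)$ of area at most $2D$ to be a system of $k$ numbered saddle connections with the following properties. It contains all $q$ marked points, and it divides the surface into two $(B+1)$-regular $k$-pieces $A$ and $A'$, named so that $\kappa(A) \le D/2$. Marked points do not contribute to $\kappa$. Call the cut \emph{heavy} if $\mu(A) \ge \Lambda k/2$.

We have shown that, for each bad $X$, there are $k$ and $q$ such that the positions of $q$ marked points admitting a heavy $k$-cut form a set of measure at least $D^{-Ck}$. Hence
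\begin{equation}
\label{firstmoment}
\PP[X \text{ is bad}] \le \sum_{k=2}^D \frac{D^{Ck}}{Z(\alpha)} \sum_{q=0}^k \int_{\cH(\alpha,0^q)} \# \{ \text{heavy $k$-cuts} \} \, e^{-\Area} \, d\nu.
\end{equation}

\emph{Step 3: Summation.} For an integer $0 \le a \le D/2$ and $\theta \in \{1/2, 1\}$, define
\[
W_\theta(k,a) = \frac{1}{Z(\alpha)} \sum_{q=0}^k \int_{\cH(\alpha,0^q)} \sum e^{-\theta \Area(A) - \Area(A')} \, d\nu,
\]
where the inner sum is over all $k$-cuts with $\lfloor \kappa(A) \rfloor = a$. For such a cut, $\Theta(A) \le a+k+1$ and $\Theta(A') \le D-a+k$.

A surface with a $k$-cut is determined by the two pieces and by the labels of the zeros and marked points on the cut. A relative cohomology class on the surface is a pair of classes on the pieces that agree on the sides. By the surjectivity noted above, $\nu$ is therefore given by $dz \, d\sigma_z(A) \, d\sigma_{-z}(A')$, where $z$ ranges over a subset of $V_k$ of volume at most $C^k$.

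Let $I$ and $I'$ be the types of the pieces, and let $J$ be the set of labels of the zeros on the cut. Since $|J| \le k$, there are at most $D^{Ck}$ choices for $J$ and for the labeling along the cut. Moreover,
\[
\frac{\Pi(\alpha)}{\Pi(\alpha_I) \, \Pi(\alpha_{I'})} = \Pi(\alpha_J) \le D^k.
\]
Each interior zero of $A$ contributes an integer at least $2$ to $\kappa(A)$, so $|I| \le a/2$. The sets $I$ and $J$ determine $I'$. Now apply Proposition \ref{pieces} to both pieces, with $B+1$ in place of $B$, and apply Proposition \ref{volumes} to $Z(\alpha)$. By Lemma \ref{factorials}, we obtain
\[
W_\theta(k,a) \le D^{Ck} \, \theta^{-a} \, \frac{a! \, (D-a)!}{D!} \sum_{0 \le i \le a/2} \binom{n}{i} \le D^{Ck} (2\theta)^{-a}.
\]

A heavy cut satisfies $\kappa(A) \ge \Lambda k/4$ or $\Area(A) \ge \Lambda k/4$. Thus the $k$-th term in \eqref{firstmoment} is at most
\[
D^{Ck} \bigg( \sum_{a \ge \Lambda k/4 - 1} W_1(k,a) + e^{-\Lambda k/8} \sum_{a} W_{1/2}(k,a) \bigg) \le D^{Ck} e^{-\Lambda k/8}.
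\]
The constant $C$ here does not depend on $\Lambda$. Taking $\Lambda = 8(C+B+1)L$ and summing over $k$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{pieces}}
\label{Pieces}

We will close up every piece in $\mathcal{P}$ with the same cap. The resulting closed surfaces lie in linear slices of strata, of complex codimension $3k$. We then bound the measure of such a slice by thickening it. The thickening uses the following norm, which is a variant of the one introduced by Avila--Gou\"{e}zel--Yoccoz \cite{AGY}.

Let $(Y,\omega)$ be a closed translation surface, and let $\Sigma$ be a finite set containing its zeros. Consider a closed complex valued one-form $\eta$ that is constant on each triangle of some triangulation of $Y$. Let $\|\eta\|$ be the largest operator norm of these constant real linear maps $\CC \to \CC$. If $\|\eta\| < 1$, then $\omega + \eta$ defines a translation structure on the same surface, with the same cone angles. The identity map then distorts tangent vectors by a relative error of at most $\|\eta\|$.

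For $v \in H^1(Y,\Sigma;\CC)$, let $\|v\|_Y$ be the infimum of $\|\eta\|$ over all such forms with periods $v$. This is a norm. If $\|v\|_Y < 1$, then the deformed surface depends only on $v$, because interpolating linearly between two choices of $\eta$ gives a path in the stratum with constant periods. We denote this surface by $Y+v$. If $\|v\|_Y \le \delta \le 1/10$, then $(Y+v)+(-v) = Y$. In addition, the areas of $Y$ and $Y+v$ agree up to a factor $1+O(\delta)$, and so do the norms $\|\cdot\|_Y$ and $\|\cdot\|_{Y+v}$.

\begin{proof}[Proof of Proposition \ref{pieces}]
We may assume that $\mathcal{P}$ is nonempty, so that $2B^{-1} D^{-B} \le |z_j| \le B$ for all $j$.

\emph{Step 1: The cap.} By Lemma \ref{steinitz}, after renumbering we may assume that the partial sums of $z$ have length at most $2B$. Put
\[
y_j = 2B + 1 + z_1 + \cdots + z_j,
\]
so that $1 \le |y_j| \le 4B+1$ and $y_0 = y_k$. The seven vectors
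\[
-z_j, \quad y_j, \quad -y_{j-1}, \quad \pm 1, \quad \pm \sqrt{-1}
\]
sum to zero. Arranged by argument, they are the sides of a convex heptagon $P_j$, possibly with some straight angles. This heptagon has bounded diameter and contains a unit square. Joining the center of that square to the corners divides $P_j$ into triangles with edges of length at most $C$ and areas at least $D^{-C}$.

In each $P_j$, glue the sides $\pm 1$ to each other and the sides $\pm\sqrt{-1}$ to each other. Also glue the side $y_j$ of $P_j$ to the side $-y_j$ of $P_{j+1}$, with indices taken modulo $k$. We call the resulting $3k$ segments \emph{auxiliary}. Given $A \in \mathcal{P}$, glue its $j$-th side to the side $-z_j$ of $P_j$.

This produces a closed connected translation surface $Y$ of area at most $\Area(A) + Ck$. It has a triangulation $\mathcal{T}_Y$ with edges of length at most $C$ and triangles of area at least $D^{-C}$. Let $\Sigma \subset Y$ consist of the interior zeros of $A$ and the images of the corners of the heptagons. Then $Y$ lies in a stratum $\cH(\alpha_I, \beta)$, in which we leave the points corresponding to $\beta$ unlabeled. Since a heptagon has angle sum $5\pi$,
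\begin{equation}
\label{dimension}
D(\alpha_I, \beta) = \Theta(A) + \frac{5k}{2} \le a + 5k \le 6D.
\end{equation}

Let $\mathbf{c}$ be the isotopy class, relative to $\Sigma$, of the labeled system of arcs formed by the sides of the heptagons. We call $\mathbf{c}$ a \emph{marking}. The pair $(Y,\mathbf{c})$ determines $A$. Let $\mathcal{M}$ be the space of all translation surfaces in these strata, equipped with an isotopy class of labeled arc systems of one of the topological types that arise. It has period coordinates and carries the measure $\nu$. Let $\mathcal{S} \subset \mathcal{M}$ be the image of $\mathcal{P}$, and let
\[
p \colon H^1(Y,\Sigma;\CC) \to \CC^{3k}
\]
denote evaluation on the auxiliary segments. The set $\mathcal{S}$ lies in a single fiber $\{ p = p_0 \}$. The kernel of $p$, with its lattice, is the space of classes on $A$ that vanish on the sides. Hence $\sigma_z$ coincides with Lebesgue measure $\sigma$ on this fiber, and
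\begin{equation}
\label{capcost}
\int_{\mathcal{P}} e^{-\theta \Area} \, d\sigma_z \le e^{Ck} \int_{\mathcal{S}} e^{-\theta \Area} \, d\sigma.
\end{equation}

\emph{Step 2: Directions transverse to the slice.} Fix $(Y,\mathbf{c}) \in \mathcal{S}$. For each auxiliary segment, there is a simple closed path in the dual graph of $\mathcal{T}_Y$ that crosses this segment once and crosses no other auxiliary segment. For the segments $1$ and $\sqrt{-1}$ of $P_j$, we take a path inside $P_j$. For $y_j$, we pass from $P_j$ to $P_{j+1}$, enter $A$, and return to $P_j$ through $A$, which is connected.

Intersection with these paths defines integral classes $f_1, \ldots, f_{3k}$. With suitable orientations, $p$ maps them to the standard basis of $\CC^{3k}$. Each $f_i$ is represented by a cocycle with values in $\{0, \pm 1\}$ on the edges of $\mathcal{T}_Y$. Extending this cocycle linearly over the triangles shows that $\|f_i\|_Y \le D^{C_0}$ for some constant $C_0$.

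Set $\delta = D^{-C_1}$, where $C_1$ is a large constant, and let $\mathcal{B}_Y = \{ v : \|v\|_Y \le \delta \}$. Let $N \le 7D$ be the complex dimension of $H^1(Y,\Sigma;\CC)$. Write $|\mathcal{B}_Y|$ for the volume of $\mathcal{B}_Y$, and $s(Y)$ for the largest volume of its intersection with a fiber of $p$. If $F$ is such an intersection, then by convexity $\mathcal{B}_Y$ contains
\[
\Big( 1 - \frac{1}{N} \Big) F + \bigg\{ \sum_{i=1}^{3k} t_i f_i : |t_i| \le \frac{\delta}{3kN D^{C_0}} \bigg\}.
\]
Computing the volume of this set by Fubini's theorem gives
\begin{equation}
\label{slice}
s(Y) \le D^{Ck} \, |\mathcal{B}_Y|.
\end{equation}

\emph{Step 3: Thickening.} Let $\mathcal{S}' \subset \mathcal{M}$ be the set of pairs $(Y+v, \mathbf{c})$ with $(Y,\mathbf{c}) \in \mathcal{S}$ and $v \in \mathcal{B}_Y$. In the identity
\[
\int_{\mathcal{S}} e^{-\theta \Area} \, d\sigma = \int_{\mathcal{S}} \int_{\mathcal{B}_Y} \frac{e^{-\theta \Area(Y)}}{|\mathcal{B}_Y|} \, dv \, d\sigma(Y),
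\]
make the change of variables $(Y,v) \mapsto (Y',v') = (Y+v,-v)$. This map is injective, since $Y = Y'+v'$, and in period coordinates it is linear and unimodular. It takes $d\sigma \, dv$ to the product of $d\nu(Y')$ with Lebesgue measure on the affine space $\{ v' : p(v') = p_0 - p(Y') \}$.

Fix $(Y',\mathbf{c}) \in \mathcal{S}'$ and one of its preimages $Y_0$. For every preimage $Y$, the norms $\|\cdot\|_Y$ and $\|\cdot\|_{Y_0}$ agree up to a factor $1+O(\delta)$. Thus $v' \in (1+O(\delta)) \mathcal{B}_{Y_0}$. Since $N\delta$ and $\delta \Area(Y)$ are small, we also have $|\mathcal{B}_Y| \ge |\mathcal{B}_{Y_0}|/2$ and $\Area(Y) \ge \Area(Y') - 1$. The integral over $v'$ is therefore at most $C e^{-\theta \Area(Y')} s(Y_0) / |\mathcal{B}_{Y_0}|$. By \eqref{slice},
\begin{equation}
\label{thicken}
\int_{\mathcal{S}} e^{-\theta \Area} \, d\sigma \le D^{Ck} \int_{\mathcal{S}'} e^{-\theta \Area} \, d\nu.
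\end{equation}

\emph{Step 4: Forgetting the marking.} We claim that a surface $Y'$ has at most $6D$ markings $\mathbf{c}$ with $(Y',\mathbf{c}) \in \mathcal{S}'$. For any such marking, the sides of the heptagons are paths in $Y'$ whose directions are everywhere within $O(\delta)$ of the prescribed ones. In particular, the first side of $P_1$ starts within angle $O(\delta)$ of one of the separatrices of $Y'$ in the prescribed direction. By \eqref{dimension}, there are at most $6D$ of these.

Suppose that two markings $\mathbf{c}_1$ and $\mathbf{c}_2$ give the same separatrix, and let $Y_1$ and $Y_2$ be corresponding preimages in $\mathcal{S}$. The identity map from $Y_2$ to $Y_1$ has derivative within $O(\delta)$ of the identity. Viewed in $Y_1$, the first side of $\mathbf{c}_2$ thus starts at the same point as the first side $e$ of $\mathbf{c}_1$, and follows $e$ with nearly the same velocity. Now $e$ is an edge of $\mathcal{T}_{Y_1}$, and all altitudes of that triangulation are much larger than $\delta$ if $C_1$ is large. So this path stays in the triangles touching $e$, and the only point of $\Sigma$ at which it can end is the endpoint of $e$. The two first sides are therefore homotopic relative to $\Sigma$.

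The angles of the heptagons are prescribed, so the next sides also start along the same separatrix. Repeating the argument around $P_1$, and then passing to $P_2, \ldots, P_k$ across the segments $y_j$, shows that $\mathbf{c}_1 = \mathbf{c}_2$. This proves the claim.

\emph{Step 5: Summation over strata.} By the claim and \eqref{zdef},
\[
\int_{\mathcal{S}'} e^{-\theta \Area} \, d\nu \le 6D \sum_{\beta} \theta^{-D(\alpha_I,\beta)-1} \, \frac{Z(\alpha_I,\beta)}{|\Aut \beta|}.
\]
Here $\beta$ ranges over multisets of nonnegative integers with $D(\alpha_I,\beta) \le a+5k$, and $\Aut \beta$ is the group permuting equal parts. For each $r$, we have
\[
\sum_{D(\beta) = r} \frac{1}{\Pi(\beta) \, |\Aut \beta|} = 1,
\]
since the summands are the probabilities of the cycle types of a uniform permutation of $r$ elements. Proposition \ref{volumes} now gives
\[
\int_{\mathcal{S}'} e^{-\theta \Area} \, d\nu \le C D^2 \, \theta^{-a-5k-1} \, \frac{(a+5k)!}{\Pi(\alpha_I)} \le D^{Ck} \, \theta^{-a} \, \frac{a!}{\Pi(\alpha_I)}.
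\]
Together with \eqref{capcost} and \eqref{thicken}, this proves the proposition.
\end{proof}

\section{Estimates for the Spectral Gap and the Diameter}
\label{Gap}

In this section we apply Theorem \ref{isoperimetric} to two triangulations of $X$. For the spectral gap we use one that is refined near the zeros, and for the diameter we use one at unit scale.

Set $\varepsilon = D^{-10}$. Let $\mathcal{E}$ be the event that $\Area(X) \in [D/2, 2D]$, that all saddle connections have length at least $\varepsilon$, and that the conclusion of Theorem \ref{isoperimetric} holds with $B = 31$. By Proposition \ref{siegelveech},
\begin{equation}
\label{goodevent}
\PP[\mathcal{E}] \ge 1 - CD^{-19}.
\end{equation}
On $\mathcal{E}$, every cylinder has circumference at least $\varepsilon$, since its boundary consists of saddle connections.

\subsection{Two Triangulations}

Let $\Sigma$ be the set of zeros of $X$, and let $d(x)$ denote the distance from $x$ to $\Sigma$. Given a continuous function $r \colon X \to (0,1]$, choose a maximal set $\mathcal{N} \subset X$ such that $d(x) \ge r(x)$ for all $x \in \mathcal{N}$, and such that distinct $x, y \in \mathcal{N}$ are at distance at least $\min \{ r(x), r(y) \}$. By maximality, every point $x \in X$ is within distance $r(x)$ of $\Sigma \cup \mathcal{N}$.

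An \emph{$r$-triangulation} is a Delaunay triangulation of $X$ with vertex set $\Sigma \cup \mathcal{N}$; see \cite[Section 4]{MS}. Each of its triangles is inscribed in an immersed Euclidean disk with no vertex in its interior. If this disk has center $o$, then its radius is at most $r(o)$.

\begin{lem}
\label{whitney}
Assume $\mathcal{E}$. Let $w$ be the minimum of $1$ and the shortest circumference of a cylinder in $X$, and set
\[
r(x) = \frac{1}{10} \min \Big\{ w, \max \big\{ \varepsilon, d(x) \big\} \Big\}.
\]
Then an $r$-triangulation is $31$-regular, and its angles are bounded below by an absolute constant. Moreover, every set $A$ of its triangles satisfies
\[
|A| \le C \Big( w^{-2} \Area(A) + L \kappa(A) + L |\partial A| \Big).
\]
\end{lem}

\begin{proof}
Consider a triangle with circumcenter $o$. Its edges have length at most $2r(o)$. Since $r$ is $\frac{1}{10}$-Lipschitz, its values on the triangle lie between $0.9\, r(o)$ and $1.1\, r(o)$.

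No edge is a loop at a regular point, since such a loop is a closed geodesic and has length at least $w \ge 10 r(o)$. If some vertex is a zero, then $r(o) \le \varepsilon/9$, so no edge is a saddle connection. Thus every edge joins two distinct vertices, at least one of which lies in $\mathcal{N}$, and it has length at least $0.9\, r(o)$. It follows that the angles are bounded below and that the area is comparable to $r(o)^2 \ge \varepsilon^2/100$. This gives regularity, as well as
\begin{equation}
\label{count}
|A| \le C \int_A r^{-2} \le C w^{-2} \Area(A) + C \int_{A \cap \{ d \le 1 \}} \max \{ \varepsilon, d \}^{-2}.
\end{equation}

Up to a null set, $X$ is the disjoint union of the maximal segments that start at a zero and realize the distance to $\Sigma$. We call these \emph{rays}. They are indexed by an angle $\phi$, and the area element is $t \, dt \, d\phi$, where $t = d(x)$. We have $\int_0^1 \max\{\varepsilon,t\}^{-2} \, t \, dt \le CL$. So the last integral in \eqref{count} is at most $CL$ times the angular measure of the rays that meet the interior of $A$.

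Such a ray either starts in $A$ or crosses an edge $e \in \partial A$. The rays that start in $A$ have angular measure $2\pi\kappa(A)$. If $e$ ends at a zero, then it has length less than $\varepsilon/2$ and lies along a single ray, so it contributes nothing.

Otherwise, $d(x) \ge c|e|$ for all $x \in e$. Indeed, if $d(x) \ge \varepsilon$, then $|e| \le Cr(x) \le Cd(x)$. If $d(x) < \varepsilon$, then $|e| \le C\varepsilon$, while the triangles at a zero contain a disk of radius $c\varepsilon$ that $e$ does not enter. The rays crossing $e$ therefore have angular measure at most $\int_e d(x)^{-1} \le C$. This proves the lemma.
\end{proof}

Let $T$ be the sum of the heights of all maximal cylinders of circumference less than $1/2$. A cylinder with circumference in $[2^{-j-1}, 2^{-j})$ has height at most $2^{j+1}$ times its area. Proposition \ref{siegelveech} thus gives
\begin{equation}
\label{thin}
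\EE[T] \le C \sum_{j \ge 1} 2^{j} \, 4^{-j} \le C.
\end{equation}

\begin{lem}
\label{unit}
Let $r \equiv 1$. For any $X$, every set $A$ of triangles in an $r$-triangulation satisfies
\[
|A| \le C \big( \mu(A) + |\partial A| + T \big).
\]
On $\mathcal{E}$, this triangulation is $31$-regular.
\end{lem}

\begin{proof}
Summing angles gives $|A| \le 2\kappa(A) + 2M$, where $M$ is the number of points of $\mathcal{N}$ that are vertices of triangles in $A$. The open balls of radius $1/4$ about these points are disjoint.

An edge has length at most $2$ and the points of $\mathcal{N}$ are $1$-separated, so each edge meets at most five of these balls. A ball that misses $\partial A$ lies in $A$, and at most $C \Area(A)$ such balls are embedded disks.

If the ball about $x \in \mathcal{N}$ is not an embedded disk, then $x$ lies in a cylinder of circumference less than $1/2$, since $d(x) \ge 1$. The points of $\mathcal{N}$ in such a cylinder are at heights differing by at least $3/4$ from each other and from the two boundaries. There are therefore at most $2T$ such points in total. This proves the bound on $|A|$.

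On $\mathcal{E}$, all edges have length at least $\varepsilon$ and all circumradii are at most $1$. Hence every triangle has area at least $\varepsilon^3/4 \ge D^{-31}$.
\end{proof}

\subsection{The Spectral Gap}

\begin{proof}[Proof of Theorem \ref{gaplower}]
By Proposition \ref{siegelveech}, we have $w^{-2} \le L$ with probability at least $1 - C/L$. Assume this and $\mathcal{E}$, and take the triangulation from Lemma \ref{whitney}. By that lemma and Theorem \ref{isoperimetric}, every set $A$ of triangles with $\mu(A) \le \mu(X)/2$ satisfies
\begin{equation}
\label{two}
\mu(A) \le CL \, |\partial A|; \qquad |A| \le CL^2 \, |\partial A|.
\end{equation}

Let $f$ be a Lipschitz function on $X$, and let $f_t$ be its mean over the triangle $t$. The triangles have diameter at most $1$ and angles bounded below. Thus, for adjacent triangles $t \sim t'$,
\begin{equation}
\label{local}
\int_t (f-f_t)^2 \le C \int_t |\nabla f|^2; \qquad (f_t - f_{t'})^2 \le C \int_{t \cup t'} |\nabla f|^2.
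\end{equation}
The second bound follows by comparing both means with the mean over the common edge. It is invariant under scaling, and so it holds no matter how small the triangles are.

Let $b$ be a median of $(f_t)$ with respect to $\mu$. Let $G_t$ be either the positive part or the negative part of $f_t - b$, and put
\[
E = \sum_{t \sim t'} \big| G_t^2 - G_{t'}^2 \big|,
\]
where the sum is over the edges of the triangulation. Apply \eqref{two} to the sets $\{ t : G_t^2 > y \}$ and integrate over $y > 0$. This gives
\begin{equation}
\label{coarea}
\sum_t \mu(t) \, G_t^2 \le CLE; \qquad \sum_t G_t^2 \le CL^2 E.
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{local}, and the second bound in \eqref{coarea},
\[
E^2 \le C \sum_{t \sim t'} (G_t - G_{t'})^2 \sum_t G_t^2 \le C L^2 E \int_X |\nabla f|^2.
\]
Hence $E \le CL^2 \int_X |\nabla f|^2$. Inserting this into the first bound in \eqref{coarea}, for both choices of $G$, and using \eqref{local} again, we obtain
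\[
\int_X (f-b)^2 \le 2 \sum_t \int_t (f-f_t)^2 + 2 \sum_t \mu(t) (f_t-b)^2 \le CL^3 \int_X |\nabla f|^2.
\]
Thus $\lambda_1(X) \ge cL^{-3}$. Since $\Area(X) \ge D/2$, the theorem follows from \eqref{scaling} and \eqref{goodevent}.
\end{proof}

\subsection{The Diameter}

\begin{proof}[Proof of Theorem \ref{diameter}]
Take the triangulation from Lemma \ref{unit}, whose triangles have diameter at most $2$. Applying that lemma to the set of all triangles shows that every $X$ satisfies
\begin{equation}
\label{crude}
\diam(X) \le C \big( D + \Area(X) + T \big).
\end{equation}

Now assume $\mathcal{E}$. Fix a triangle, and let $A_j$ be the ball of radius $j$ about it in the dual graph. As long as $\mu(A_j) \le \mu(X)/2$, Lemma \ref{unit} and Theorem \ref{isoperimetric} give
\[
|A_j| \le C_2 \big( L |\partial A_j| + T \big)
\]
for some constant $C_2$. For these $j$ we also have $|A_j| > j$ and $|A_{j+1}| \ge |A_j| + |\partial A_j|/3$. Hence, once $j \ge 2C_2 T$,
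\[
|A_{j+1}| \ge \Big( 1 + \frac{1}{6 C_2 L} \Big) |A_j|.
\]
There are at most $2D^{32}$ triangles, so $\mu(A_j) > \mu(X)/2$ for some $j \le C(T+L^2)$. Any two balls of measure greater than $\mu(X)/2$ share a triangle. Therefore $\diam(X) \le C(T+L^2)$ on $\mathcal{E}$.

On the complement of $\mathcal{E}$ we use \eqref{crude}. By \eqref{goodevent}, \eqref{thin}, and the Cauchy--Schwarz inequality,
\[
\EE \big[ \diam(X) \big] \le CL^2 + C \, \EE[T] + C \, \EE \big[ (D + \Area(X))^2 \big]^{1/2} D^{-19/2} \le CL^2.
\]
By \eqref{scaling} and independence, the left side equals $\EE[\Area(X)^{1/2}] \, \EE_1[\diam]$. Since $\EE[\Area(X)^{1/2}] \ge c\sqrt{D}$, the theorem follows.
\end{proof}

\section{An Upper Bound in the Principal Stratum}
\label{Upper}

In this section $\alpha = (1^{2g-2})$, so $D = 4g-4$. We prove Theorem \ref{gapupper} by finding a large embedded square that contains no zero. Set
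\[
s = \Big( \frac{L}{512} \Big)^{1/2}; \qquad K = \lfloor D^{1/8} \rfloor.
\]
Given $X$, choose $K$ independent uniform points, and let $I_1, \ldots, I_K$ be the horizontal segments of length $s$ extending to the right from them. We use $\PP$ also for the joint law. Almost surely, the segments are disjoint and avoid the zeros, and $X$ has no vertical or horizontal saddle connection. In particular, the vertical flow is minimal. We say that an event holds \emph{with high probability} if its probability tends to one as $g$ tends to $\infty$.

\subsection{Short Vertical Returns}

\begin{lem}
\label{returns}
With high probability, both of the following hold.
\begin{enumerate}
\item No vertical segment of length at most $2s$ that avoids the zeros joins some $I_j$ to itself.
\item No zero is joined by vertical segments of length at most $2s$ to two different segments $I_j$ and $I_{j'}$.
\end{enumerate}
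\end{lem}

\begin{proof}
We may assume that $\Area(X) \ge D/2$. Given $X$, a fixed zero is joined to $I_j$ as in (2) with probability at most $16s^2/D$, independently for different $j$. So (2) fails with probability at most $CK^2 s^4/D$, which tends to zero.

For (1), fix $j$, and let $x$ be the left endpoint of $I_j$. The first return map of the vertical flow to $I_j$ decomposes $X$ into rectangles, as in Veech's zippered rectangle construction \cite{Vee}. If (1) fails for $I_j$, then one of these rectangles has height at most $2s$. Choose the leftmost such rectangle and increase its width by $2s$, leaving the other rectangles unchanged.

This gives a surface $Y \in \cH(\alpha)$ with $\Area(Y) \le \Area(X) + 4s^2$, in which $I_j$ has become a segment $I'$ of length $3s$ starting at $x$. The map $(X,x) \mapsto (Y,x)$ is locally a translation in the period coordinates of $\cH(\alpha,0)$, so it preserves $\nu$. It is injective, since the widened rectangle is the only one over $I'$ of width greater than $2s$.

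The top and the bottom of that rectangle are offset along $I'$ by at most $s$, which is less than its width. It therefore contains closed geodesics of length at most $3s$. Thus $I'$ meets a maximal cylinder $\mathcal{C}$ of circumference at most $3s$. The starting points $x$ for which $I'$ meets a given such $\mathcal{C}$ form a set of area at most $\Area(\mathcal{C}) + 18s^2$. By Proposition \ref{siegelveech}, (1) fails for $I_j$ with probability at most
\[
\frac{2}{D} \, e^{4s^2} \, \EE \bigg[ \sum_{\mathcal{C}} \big( \Area(\mathcal{C}) + 18s^2 \big) \bigg] \le \frac{C s^4 D^{1/128}}{D}.
\]
A union bound over $j$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{gapupper}}

We will resample the heights of the zeros. Surgeries that move a zero in this way are standard; compare \cite{EMZ,BRV}.

\begin{proof}[Proof of Theorem \ref{gapupper}]
For a zero $z$, let $u_z$ be the least distance from $z$ to $\bigcup_j I_j$ along its two downward separatrices, and let $j(z)$ be the index of the segment that achieves it. Define $v_z$ in the same way using the upward separatrices, and put $\ell_z = u_z + v_z$.

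For $0 < t < v_z$, we can move $z$ upward by $t$: we cut along the two upward separatrices for length $t$ and reglue the four banks crosswise. We can similarly move $z$ downward by any $t < u_z$. These moves are translations in relative period coordinates, and those at different zeros commute. They preserve the area, the measure $\nu$, the segments $I_j$, and all $\ell_{z'}$ and $j(z')$. Among the numbers $u_{z'}$, a move at $z$ changes only $u_z$.

Let $\mathcal{F}$ be the $\sigma$-algebra of events invariant under these moves. It follows that, conditionally on $\mathcal{F}$, the variables $u_z$ are independent and uniform on $(0,\ell_z)$. Define
\[
N_j = \# \{ z : j(z) = j, \ u_z \le s \}; \qquad \xi_j = \EE[N_j \mid \mathcal{F}] = \sum_{j(z) = j} \min \Big\{ 1, \frac{s}{\ell_z} \Big\}.
\]
Conditionally on $\mathcal{F}$, the $N_j$ are independent, and each is a sum of independent Bernoulli variables.

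We first show that many of the $\xi_j$ are small. The variable $N_j$ is at most the number of downward separatrices that meet $I_j$ within distance $s$ of their zero. Given a surface $X$ of area at least $D/2$, these numbers are independent for different $j$ and have mean at most $2s^2$. By Markov's inequality and the law of large numbers, with high probability at least $K/3$ indices satisfy $N_j \le 4s^2$.

If $\xi_j \ge 16s^2$, then Chebyshev's inequality gives $\PP[N_j \le 4s^2 \mid \mathcal{F}] \le s^{-2}$. So, with high probability, at most $K/12$ indices satisfy both $\xi_j \ge 16s^2$ and $N_j \le 4s^2$. Thus at least $K/4$ indices satisfy $\xi_j < 16s^2$.

Next, the conclusions of Lemma \ref{returns} imply that $\ell_z > 2s$ for every $z$. Otherwise, by (2), a downward and an upward separatrix of $z$ would meet the same segment, with total length at most $2s$. At a simple zero, any such pair of separatrices forms an angle $\pi$ on one side. Pushing the pair slightly to that side would contradict (1).

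The two properties just established are $\mathcal{F}$-measurable. When they hold, at least $K/4$ indices $j$ satisfy
\[
\PP[N_j = 0 \mid \mathcal{F}] = \prod_{j(z) = j} \Big( 1 - \frac{s}{\ell_z} \Big) \ge e^{-2\xi_j} \ge e^{-32s^2} = D^{-1/16}.
\]
Since $K D^{-1/16}$ tends to $\infty$, with high probability there is an index $j$ with $N_j = 0$.

Flow this segment $I_j$ upward for time $s$. If it met a zero $z$, then we would have $u_z \le s$, and $j(z) = j$ by Lemma \ref{returns}(2). This contradicts $N_j = 0$. By Lemma \ref{returns}(1), the region swept out is therefore an embedded Euclidean square of side $s$.

Let $f$ be the first Dirichlet eigenfunction of this square, extended by zero. Then $\int_X |\nabla f|^2 = 2\pi^2 s^{-2} \int_X f^2$. By the Cauchy--Schwarz inequality,
\[
\min_{b} \int_X (f-b)^2 \ge \Big( 1 - \frac{s^2}{\Area(X)} \Big) \int_X f^2.
\]
Hence $\lambda_1(X) \le Cs^{-2} \le C/L$ with high probability. Since $\Area(X) \le 2D$ with high probability, the theorem follows from \eqref{scaling}.
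\end{proof}

\begin{thebibliography}{99}

\bibitem{AggSV} A. Aggarwal, Large Genus Asymptotics for Siegel--Veech Constants, \emph{Geom. Funct. Anal.} \textbf{29}, 1295--1324, 2019.

\bibitem{AggV} A. Aggarwal, Large Genus Asymptotics for Volumes of Strata of Abelian Differentials, With an Appendix by A. Zorich, \emph{J. Amer. Math. Soc.} \textbf{33}, 941--989, 2020.

\bibitem{AM} N. Anantharaman and L. Monk, Friedman--Ramanujan Functions in Random Hyperbolic Geometry and Application to Spectral Gaps II, preprint, 2025.

\bibitem{AGY} A. Avila, S. Gou\"{e}zel, and J.-C. Yoccoz, Exponential Mixing for the Teichm\"{u}ller Flow, \emph{Publ. Math. IHES} \textbf{104}, 143--211, 2006.

\bibitem{BRV} L. Bowen, K. Rafi, and H. Vallejos, Benjamini--Schramm Limits of High Genus Translation Surfaces, preprint, arXiv:2501.03474.

\bibitem{BCL} T. Budzinski, G. Chapuy, and B. Louf, Distances and Isoperimetric Inequalities in Random Triangulations of High Genus, preprint, arXiv:2311.04005.

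\bibitem{CM} R. Cao and A. Martinez de la Rosa, Clusters of Zeros on Random Translation Surfaces of Large Genus, preprint, arXiv:2612.37757.

\bibitem{CMSZ} D. Chen, M. M\"{o}ller, A. Sauvaget, and D. Zagier, Masur--Veech Volumes and Intersection Theory on Moduli Spaces of Abelian Differentials, \emph{Invent. Math.} \textbf{222}, 283--373, 2020.

\bibitem{EMZ} A. Eskin, H. Masur, and A. Zorich, Moduli Spaces of Abelian Differentials: The Principal Boundary, Counting Problems, and the Siegel--Veech Constants, \emph{Publ. Math. IHES} \textbf{97}, 61--179, 2003.

\bibitem{GS} V. S. Grinberg and S. V. Sevast'yanov, Value of the Steinitz Constant, \emph{Funct. Anal. Appl.} \textbf{14}, 125--126, 1980.

\bibitem{Mas} H. Masur, Interval Exchange Transformations and Measured Foliations, \emph{Ann. Math.} \textbf{115}, 169--200, 1982.

\bibitem{MRR} H. Masur, K. Rafi, and A. Randecker, Expected Covering Radius of a Translation Surface, \emph{Int. Math. Res. Not.} \textbf{2022}, 7967--8002, 2022. Statements are numbered as in arXiv:1809.10769.

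\bibitem{MRR2} H. Masur, K. Rafi, and A. Randecker, Lengths of Saddle Connections on Random Translation Surfaces of Large Genus, preprint, arXiv:2412.08727.

\bibitem{MS} H. Masur and J. Smillie, Hausdorff Dimension of Sets of Nonergodic Measured Foliations, \emph{Ann. Math.} \textbf{134}, 455--543, 1991.

\bibitem{Mir} M. Mirzakhani, Growth of Weil--Petersson Volumes and Random Hyperbolic Surfaces of Large Genus, \emph{J. Differential Geom.} \textbf{94}, 267--300, 2013.

\bibitem{Ran} A. Randecker, Large-Genus Asymptotics of Saddle Connection Siegel--Veech Constants, preprint, arXiv:2505.23711.

\bibitem{Vee} W. A. Veech, Gauss Measures for Transformations on the Space of Interval Exchange Maps, \emph{Ann. Math.} \textbf{115}, 201--242, 1982.

\bibitem{YY} P. C. Yang and S.-T. Yau, Eigenvalues of the Laplacian of Compact Riemann Surfaces and Minimal Submanifolds, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} \textbf{7}, 55--63, 1980.

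\end{thebibliography}

\end{document}
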